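# The nilpotence and thick subcategory theorems for cellular motivic spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the thick tensor ideals of finite $p$-complete cellular motivic spectra over $\mathbb C$, for every prime $p$, and prove the corresponding nilpotence theorem. Apart from the classical Morava $K$-theories, all primes come from formal groups with an action of $\mathbb Z/p$ or $\alpha_{p^r}$, possibly trivial. There are continuum many. Over $\mathbb R$ we prove the nilpotence theorem for $2$-complete Artin–Tate spectra and find all primes. The main new tool is a detection theorem for unipotent group schemes that need not be finite.

## 1. Introduction

Levine [Le] and Heller–Ormsby [HO1, HO2] proved that classical stable homotopy theory embeds in the motivic theory over $\mathbb C$, and $C_2$-equivariant stable homotopy theory in the motivic theory over $\mathbb R$. In weight zero, nilpotence and thick ideals are therefore understood [DHS, HS, BS]. We determine what happens when all weights are allowed.

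Fix a prime $p$. Let $\mathcal C$ be the thick subcategory of $p$-complete $\mathbb C$-motivic spectra generated by the spheres $S^{a,b}$. The classical theorems fail in $\mathcal C$. For example, at $p=2$ the Hopf map $\eta$ is not nilpotent, although algebraic cobordism does not detect it.

### Previous work

- Joachimi [Jo], Hornbostel [Ho] and Heller–Ormsby [HO3] began the study of motivic nilpotence and thick ideals. Andrews [An], Gheorghe [Gh] and Krause [Kr] found countable families of exotic periodicities. See [Mo] for a recent survey.
- Barthel–Heard [BH] proved a weak nilpotence theorem for $BP_*BP$-comodules, which reduces the question to the height strata.
- Palmieri proved nilpotence theorems over the Steenrod algebra, at $p=2$ in [P1, P2] and recently at odd primes in [P3]. He conjectured a classification of thick subcategories in [P2]. The paper [P3] uses unpublished work of Burklund, Levy and Pstrągowski, which I have not seen.
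- Schemeil–Sparks [SS] solved the linearized problem, for Artin–Tate motives with $\mathbb F_p$-coefficients.

To my knowledge, neither the primes nor the thick ideals of $\mathcal C$ had been determined for any $p$.

### The points

For $X\in\mathcal C$, the object $X/\tau$ corresponds to a perfect complex $\mathcal F_X$ on the moduli stack $\mathcal M$ of formal groups over $\mathbb Z_p$. Its fibre at a formal group $\Gamma$ over a field $K$ is a complex of representations of the group scheme $\operatorname{Aut}(\Gamma)$.

For $0\le r\le\infty$ write
$$\alpha_{p^r}=\operatorname{Spec}\mathbb F_p[s^{1/p^r}]/(s),$$
with every $s^{1/p^j}$ primitive. On a representation of $\alpha_{p^r}$, let $u$ be the coefficient of $s^{1/p}$ in the coaction. On a representation of $\mathbb Z/p=\langle\gamma\rangle$ in characteristic $p$, let $u=\gamma-1$. In both cases $u^p=0$.

Let $V$ be the affine $\mathbb F_p$-scheme of power series
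$$\phi_s(x)=x+\sum_{i\ge1}\xi_i(s)\,x^{p^i},\qquad \xi_i\in R[s^{1/p^i}]/(s),\qquad \phi_{s+s'}=\phi_s\circ\phi_{s'}.$$
By Lemma 5.1, its points over an algebraically closed field are exactly the actions of the finite group schemes $\alpha_{p^r}$ on $\widehat{\mathbb G}_a$. The least possible $r$ is the *depth* of the point. Put $\phi_m=x+s^{1/p}x^{p^m}$. A subset of $V$ is *invariant* if its geometric points are stable under conjugation by $\operatorname{Aut}(\widehat{\mathbb G}_a)$ and under rescaling $s$.

Define $\operatorname{supp}X$ by the following table.

| Point | Data | It lies in $\operatorname{supp}X$ when |
|---|---|---|
| $k_n$, $0\le n\le\infty$ | Morava $K$-theory | $K(n)_*X(\mathbb C)\ne0$ |
| $a_n$, $0\le n<\infty$ | $\Gamma$ of height $n$ | the fibre of $\mathcal F_X$ is nonzero |
| $e_m$, $m\ge1$ | $\Gamma$ of height $(p-1)m$, with an automorphism $\gamma$ of order $p$ | the fibre is not perfect over $K[u]/u^p$ |
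| $\phi\in V$ | $\widehat{\mathbb G}_a$ with the action $\phi$ | the fibre is not perfect over $K[u]/u^p$ |

We write $a_\infty$ for the trivial action in $V$. Points other than the $k_n$ are called *algebraic*. The *height* of a point is the height of its formal group, or $n$ for $k_n$.

### Results

For an affine group scheme $H$ over a field, let $\mathcal K(H)$ be the bounded derived category of its finite-dimensional representations. A *test pair* $(\Gamma,H)$ is a formal group $\Gamma$ over an algebraically closed field that is a $\mathbb Z_p$-algebra, together with a subgroup $H\subset\operatorname{Aut}(\Gamma)$. We require $H$ to be trivial or, in characteristic $p$, isomorphic to $\mathbb Z/p$ or $\alpha_{p^r}$ with $r<\infty$.

**Theorem A (nilpotence).** *A map in $\mathcal C$ is $\otimes$-nilpotent if and only if its Betti realization and its images in $\mathcal K(H)$, for all test pairs, are $\otimes$-nilpotent. The same holds for nilpotence of graded self-maps under composition.*

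**Theorem B (classification).**

1. *The primes of $\mathcal C$ are exactly the subcategories $\{X: z\notin\operatorname{supp}X\}$, for $z$ in the table. Two distinct points give the same prime if and only if both lie in $V$ and belong to the same invariant closed subsets.*
2. *A nonempty set $Z$ of points is the support of an object of $\mathcal C$ if and only if the following conditions hold.*
   - *(a) $Z\cap V$ is an invariant closed subset cut out by finitely many equations.*
   - *(b) $Z$ contains $a_\infty$, and contains $a_n$ and $e_n$ for all large $n$. It contains $k_\infty$ if and only if it contains some $k_n$ with $n<\infty$.*
   - *(c) $Z$ is closed under the arrows*
$$k_n\to k_{n+1},\quad k_n\to a_n,\quad a_n\to a_{n+1},\quad e_m\to e_{m+1},\quad e_m\to a_{(p-1)m},\quad e_m\to\phi_m.$$

*Consequently $Y$ lies in the thick ideal generated by $X$ if and only if $\operatorname{supp}Y\subset\operatorname{supp}X$. The thick ideals of $\mathcal C$ correspond bijectively to the unions of sets as in (2).*

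Now let $p=2$. Let $\mathcal C_{\mathbb R}$ be the thick subcategory of $2$-complete $\mathbb R$-motivic spectra generated by the Tate twists of $\operatorname{Spec}\mathbb R_+$ and $\operatorname{Spec}\mathbb C_+$. Thus it is generated by twisting the image of the Heller–Ormsby functor. An object $X$ determines perfect complexes $\mathcal F^h_X$ on $\mathcal M\times BC_2$ and $\mathcal F^\Phi_X$ on $\mathcal M_{\mathbb F_2}$, defined in §6.

**Theorem C (the real case).** *The following functors jointly detect nilpotence in $\mathcal C_{\mathbb R}$, and every prime is pulled back along one of them:*

- *$C_2$-equivariant Betti realization;*
- *the fibres of $\mathcal F^h$ in $\mathcal K(H\times C_2)$, for test pairs $(\Gamma,H)$;*
- *the fibres of $\mathcal F^\Phi$ in $\mathcal K(H)$, for test pairs of characteristic $2$.*

The primes of these target categories are known [BS, FP], so this gives all primes of $\mathcal C_{\mathbb R}$. We do not determine the coincidences and inclusions among them.

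The main algebraic input is the following theorem. Here *unipotent* means an inverse limit of a sequence of unipotent group schemes of finite type.

**Theorem D (unipotent detection).** *Let $G$ be unipotent over an algebraically closed field of characteristic $p$. Consider the closed subgroups $E\subset G_K$, over algebraically closed extensions $K$, such that $K[E]$ is generated by primitive elements, and the primitives $c$ with $c^p=0$ span a space of dimension at most one. Restriction to these subgroups is a detecting family for $\mathcal K(G)$, in the sense of §3.*

Its proof adapts ideas of Serre, Quillen–Venkov and Suslin–Friedlander–Bendel from finite groups and finite group schemes. It also uses passage to generic points, as in [BIKP]. The constructions in §7 use J. Smith's idempotents [Ra, Appendix C].

## 2. Results used

All tensor triangulated (tt) categories below are rigid and essentially small. We write $\langle X\rangle$ for the thick ideal generated by $X$.

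**(T) Tensor triangular geometry** [B1, B2]. Thick ideals are radical and correspond to unions of supports. The supports are exactly the subsets of the spectrum that are constructible and closed under specialization. An ideal disjoint from a multiplicative set of objects lies in a prime disjoint from that set. If $\zeta:L\to1$ with $L$ invertible, then $\zeta^{\otimes2}\otimes\operatorname{cone}\zeta=0$.

**(F) Formal groups** [Go, Dr]. Let $\mathcal M_{\ge n}$ be the locus $p=v_1=\dots=v_{n-1}=0$, with $\mathcal M_{\ge0}=\mathcal M$. Let $\mathcal K_n\subset\operatorname{Perf}(\mathcal M_{\ge n})$ be the thick subcategory generated by the powers of $\omega$.

The height $0$ stratum is $B\mathbb G_m$ over $\mathbb Q_p$. Over $\overline{\mathbb F}_p$, the stratum of finite height $n\ge1$ is the classifying stack of the Morava stabilizer group. The stratum of infinite height is $B(U\rtimes\mathbb G_m)$, where $U$ is the group of strict automorphisms of $\widehat{\mathbb G}_a$. The cobar complex shows that $\mathcal K_\infty=\mathcal K(U\rtimes\mathbb G_m)$ is the colimit of the $\mathcal K_n$.

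A pair $(\Gamma,\gamma)$ defining $e_m$ is a formal $\mathbb Z_p[\zeta_p]$-module of height $m$. It is unique over an algebraically closed field, and $\gamma(x)=x+cx^{p^m}+\cdots$ with $c\neq0$. Such a module of height $m+1$ has a deformation over $K[[z]]$ with generic height $m$.

**(M) The motivic deformation** [GWX, Ps]; see also [BHS, §1]. Betti realization is fully faithful on $\mathcal C[\tau^{-1}]$. The cofibre $C\tau$ is a commutative algebra, and its finite cellular modules form a tt-category equivalent to $\mathcal K_0$. This defines $\mathcal F_X$, whose underlying complex of $BP_*$-modules is $BPGL\otimes X/\tau$. Every generalized Moore spectrum $M$ has a lift $\nu M\in\mathcal C$ with $\mathcal F_{\nu M}=BP_*M$.

**(G) Small group schemes** [BCR, SFB2, FP]. Let $H=\mathbb Z/p$ or $\alpha_{p^r}$, with $1\le r<\infty$. The complexes that are perfect over $K[u]/u^p$ form a prime $\mathfrak u$ of $\mathcal K(H)$. Every prime is the preimage of $\mathfrak u$ under an endomorphism of $H$, possibly zero, defined over an extension field.

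For $G$ of finite type and $X\in\mathcal K(G)$, the set of $\phi$ with $\phi^*X\notin\mathfrak u$ is closed in the affine finite type scheme $V_r(G)=\operatorname{Hom}(\alpha_{p^r},G)$.

**(FS) Universal classes** [FS], [SFB1, Theorem 5.2]. There are classes $\mathfrak{gl}_N^{(r)\vee}\to1[2p^{l-1}]$ in $\mathcal K(GL_N)$, for $1\le l\le r$, over $\mathbb F_p$. Their sources are trivial on the $r$-th Frobenius kernel. Pull them back along $\phi\in V_r(GL_N)(K)$ and restrict to $K[u]/u^p$. The resulting scalars are the $p^r$-th powers of the standard homogeneous coordinates of $\phi$.

**(St) Steinberg idempotents** [Ja, II.10 and II.E]. For $d,r\ge1$ there are $\ell\geq 1$ and an idempotent $\varepsilon\in\mathbb Z_p[S_\ell]$ with the following properties. Put $S_{d,r}(W)=\varepsilon W^{\otimes \ell}$. For a vector space $W$ in characteristic $p$:

- $S_{d,r}(W)=0$ if $\dim W<d$;
- if $\dim W=d$, then $S_{d,r}(W)$ is a determinant twist of the $r$-th Steinberg module.

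One takes a primitive idempotent for the $p$-regular partition $(p^r-1)(d,d-1,\dots,1)$.

The $r$-th Steinberg module is projective over the $r$-th Frobenius kernel. It is therefore $u$-free along every nontrivial homomorphism $\alpha_{p^r}\to GL_d$. The first Steinberg module is projective over $GL_d(\mathbb F_p)$, so by Jordan form it is $u$-free along every nontrivial $\mathbb Z/p\to GL_d(K)$.

## 3. Systems of morphisms

A *system* in a tt-category is a set $\Sigma$ of morphisms $1\to Y$ that contains $\mathrm{id}_1$ and is closed under $\otimes$. It is *nonzero* if none of its members is zero. It *survives* along a tt-functor if its image is nonzero. A family of tt-functors is *detecting* if every nonzero system survives along one of them.

A morphism $g$ is *$\Sigma$-null* if $g\otimes f=0$ for some $f\in\Sigma$. An object is null if its identity is null. The null objects form a thick ideal [B2, §2].

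**Lemma 3.1.** *A detecting family detects $\otimes$-nilpotence of maps and nilpotence of graded self-maps. Every prime is pulled back along a member of the family.*

*Proof.* If $g$ is not $\otimes$-nilpotent, its adjoint generates a nonzero system. If a self-map $g$ is not nilpotent, the adjoints of its iterates generate a nonzero system, since $g^{n_1}\otimes\dots\otimes g^{n_k}=0$ implies $g^{n_1+\dots+n_k}=0$.

Given a prime $\mathfrak p$, let $\Sigma$ be generated by
$$1\to\operatorname{cone}(a\otimes a^\vee\to1)\quad(a\in\mathfrak p),\qquad 1\to b\otimes b^\vee\quad(b\notin\mathfrak p).$$
This system is nonzero even in the Verdier quotient by $\mathfrak p$. Suppose it survives along $\Phi$. The null ideal of $\Phi\Sigma$ contains every $\Phi(a)$ and no $\Phi(b)$. By (T) it lies in a prime containing no $\Phi(b)$. The preimage of that prime is $\mathfrak p$. ∎

**Lemma 3.2.** *Let $v:L\to1$ with $L$ invertible, and suppose $1\to\operatorname{cone}v$ is the unit of a commutative algebra. Then inverting $v$ and base change to $\operatorname{cone}v$ form a detecting family.*

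*Proof.* If $\Sigma$ survives along neither functor, some $f\in\Sigma$ is divisible by $v$ and some $g\in\Sigma$ is killed by $v^N$. Then $f^{\otimes N}\otimes g=0$. ∎

## 4. Detection for unipotent groups

Let $E$ be unipotent over an algebraically closed field $K$ of characteristic $p$. Let
$$M=H^1(E,K)=\operatorname{Hom}(E,\mathbb G_a)$$
be the space of primitives in $K[E]$, and write $Fc=c^p$ for the $p$-th power in $K[E]$. For $c\in M$, let $b(c)\in H^2(E,K)$ be the class of
$$\sum_{0<i<p}\tfrac1p\tbinom pi\,c^i\otimes c^{p-i}.$$
The map $b$ is additive and $p$-semilinear. For $p=2$ it is the cup square.

**Lemma 4.1.** *Let $c\in M$. If a system $\Sigma$ does not survive on $\ker c$, then $\bigotimes_{i=0}^j\operatorname{cone}b(F^ic)$ is $\Sigma$-null for some $j$.*

*Proof.* Regard representations of $\mathbb G_a=\operatorname{Spec}K[t]$ as representations of $E$ through $c$. Let $P_a\subset K[t]$ consist of the polynomials of degree less than $a$. Write $(-)^{(j)}$ for Frobenius twist.

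Suppose $f:1\to Y$ in $\Sigma$ vanishes on $\ker c$. By Shapiro's lemma it vanishes in $Y\otimes K[\operatorname{im}c]$. The module $K[t]$ is injective over $\operatorname{im}c$, so there is an equivariant map $K[\operatorname{im}c]\to K[t]$ preserving $1$. Thus $f$ vanishes in $Y\otimes K[t]$, and hence in some $Y\otimes P_a$. In other words, $1\to P_a$ is null.

Choose $j$ with $p^j\ge a$. The inclusion $P_{p^j}\to P_{2p^j}$ factors through $P_{p^j}\to P_{p^j}\otimes P_a$, so its tensor product with $f$ is zero. Multiplication of polynomials identifies this inclusion with
$$P_{p^j}\otimes\bigl(1\to P_2^{(j)}\bigr).$$
Here $P_2^{(j)}$ is the cone of a class $\lambda:1[-1]\to1$. So $P_{p^j}\otimes f$ is divisible by $\lambda$. Since $\lambda^{\otimes2}$ kills $P_2^{(j)}$, the object $P_{p^j}^{\otimes2}\otimes P_2^{(j)}$ is null.

Now $P_{p^j}=\bigotimes_{i<j}P_p^{(i)}$, and $P_p=\operatorname{Sym}^{p-1}P_2$ is a summand of $P_2^{\otimes(p-1)}$. Hence $\bigotimes_{i\le j}P_p^{(i)}$ is null. Finally, the extension
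$$0\to K\to P_p\xrightarrow{d/dt}P_p\to K\to0$$
represents a nonzero multiple of $b(t)$. Therefore $\operatorname{cone}b(F^ic)\in\langle P_p^{(i)}\rangle$. ∎

**Lemma 4.2.** *Let $\Sigma$ be a nonzero system in $\mathcal K(E)$. There are an algebraically closed extension $K'/K$ and a $K'$-algebra map $\theta:H^{ev}(E_{K'},K')\to K'$ with the following property. If $\zeta_1,\dots,\zeta_m$ are homogeneous and killed by $\theta$, then $\bigotimes\operatorname{cone}\zeta_i$ is not $\Sigma_{K'}$-null.*

*Proof.* By Zorn's lemma we may assume that $\Sigma$ is a maximal nonzero system. For a finite set $I\subset\Sigma\times\mathbb N$, let $Y_I$ be the tensor product of the corresponding targets. The homological functor
$$h(Z)=\operatorname*{colim}_I\operatorname{Hom}^*(1,Z\otimes Y_I)$$
kills null morphisms, and $N=h(1)$ is nonzero.

Let $\zeta\in H^{ev}(E,K)$ be homogeneous. If its cone is null, then $\zeta$ acts invertibly on $N$. Otherwise the coevaluation of its cone belongs to $\Sigma$, by maximality, and so $\zeta^2N=0$. The elements of the second kind therefore generate a homogeneous prime $\mathfrak a$. Embed $H^{ev}(E,K)/\mathfrak a$ in an algebraically closed field $K'$, and extend $K'$-linearly to obtain $\theta$.

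The given $\zeta_i$ lie in $A\otimes_KK'$ for a finitely generated graded subalgebra $A\subset H^{ev}(E,K)$. Let $\mathfrak q\subset A\otimes_KK'$ be the prime generated by the homogeneous elements killed by $\theta$. It lies over $\mathfrak a\cap A$. All localizations below are homogeneous.

Since $\mathfrak a\cap A$ is finitely generated, $N$ has a finite filtration whose quotients are free over the graded residue field $\kappa$ of that prime. The graded local ring $(\kappa\otimes_KK')_{\mathfrak q}$ is noetherian and regular, because $K$ is perfect. Choose a homogeneous regular system of parameters $z_1,\dots,z_d\in\mathfrak q$. It is a regular sequence on $N'=(N\otimes_KK')_{\mathfrak q}$.

Define $h'$ over $K'$ by the same formula as $h$. Then, up to a shift,
$$h'\Bigl(\bigotimes\operatorname{cone}z_i\Bigr)_{\mathfrak q}=N'/(z_1,\dots,z_d).$$
This module is nonzero and killed by a power of $\mathfrak q$. Both properties persist on tensoring the argument with each $\operatorname{cone}\zeta_i$, since $\zeta_i$ acts nilpotently. So $\bigotimes\operatorname{cone}\zeta_i$ is not null. ∎

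**Lemma 4.3.** *Let $\theta:H^{ev}(E,K)\to K$ be a $K$-algebra map. Suppose that the linear functionals*
$$\ell_j(c)=\theta\bigl(b(F^jc)\bigr)^{1/p^{j+1}}\qquad(j\ge0)$$
*separate the points of $M$. Then $M$ generates $K[E]$, and $\dim\ker(F|_M)\le1$.*

*Proof.* On $\ker F$ only $\ell_0$ can be nonzero. This gives the second assertion.

Let $\bar E$ be the quotient of $E$ whose coordinate ring is generated by $M$. That ring is the restricted enveloping algebra of $M$. As a coalgebra it is $\bigotimes K[c_i]/c_i^p$, for an ordered basis $c_i$ of $M$. Hence $H^2(\bar E,K)$ has basis $c_ic_j$ $(i<j)$ and $b(c_i)$.

Suppose $E\to\bar E$ has a nontrivial kernel $E'$. By unipotence, $H^1(E',K)^{\bar E}\ne0$. Since $H^1(\bar E,K)=H^1(E,K)$, the five-term sequence gives a nonzero class
$$\kappa=\sum_\nu y_\nu z_\nu+b(c)\in H^2(\bar E,K),\qquad y_\nu,z_\nu,c\in M,$$
that vanishes on $E$.

We apply the Steenrod operations in Hopf algebra cohomology [Ma, §11], indexed so that $P^0$ is induced by Frobenius. For odd $p$, the only nonzero operations on $y\in M$ and on $b(y)$ are, up to a fixed sign,
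$$P^0y=Fy,\quad \beta P^0y=b(y),\quad P^0b(y)=b(Fy),\quad P^1b(y)=b(y)^p.$$
Let $j\ge1$. Apply $\beta P^0$ to $\kappa$, followed by the $j-1$ operations $P^1,P^p,\dots,P^{p^{j-2}}$. The Cartan formula gives
$$\sum_\nu \Bigl(b(y_\nu)^{p^{j-1}}F^jz_\nu-F^jy_\nu\,b(z_\nu)^{p^{j-1}}\Bigr)=0$$
on $E$. Applying $\beta P^{p^{j-1}}$ gives
$$\sum_\nu \Bigl(b(y_\nu)^{p^j}b(F^jz_\nu)-b(F^jy_\nu)\,b(z_\nu)^{p^j}\Bigr)=0.\tag{1}$$
For $p=2$, equation (1) follows by applying $Sq^{2^{j-1}}\cdots Sq^2Sq^1$ to $\kappa$ and squaring.

Put $w=\sum y_\nu\wedge z_\nu\in\Lambda^2M$. Evaluating (1) by $\theta$ shows that $(\ell_0\wedge\ell_j)(w)=0$. The same argument for $(P^0)^i\kappa$ shows that $(\ell_i\wedge\ell_{i+j})(w)=0$. The $\ell_i$ span the dual of every finite-dimensional subspace of $M$, so $w=0$.

Thus $\kappa=b(c')$ for some $c'\in M$. Applying $(P^0)^j$ shows that $\ell_j(c')=0$ for all $j$. So $\kappa=0$, a contradiction. ∎

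**Proof of Theorem D.** Let $\Sigma$ be a nonzero system, and write $G=\lim G_n$ with $G_n$ of finite type. We first find a minimal subgroup on which $\Sigma$ survives.

Start with $G$, and consider $n=1,2,\dots$ in turn. Suppose that, over some algebraically closed extension, $\Sigma$ survives on a closed subgroup of the current group that has strictly smaller image in $G_n$. Then pass to that field and that subgroup. For each $n$ this process stops, since $G_n$ is noetherian over the union of the fields involved.

Take the union $K$ of all the fields and the intersection $E$ of all the subgroups. Cohomology commutes with filtered colimits of coordinate rings, so $\Sigma$ survives on $E$. By construction, it survives on no proper closed subgroup of any $E_{K'}$.

Choose $K'$ and $\theta$ by Lemma 4.2. Suppose a nonzero primitive $c$ of $E_{K'}$ has $\ell_j(c)=0$ for all $j$. Lemmas 4.1 and 4.2 then show that $\Sigma$ survives on $\ker c$, contradicting minimality. So Lemma 4.3 applies to $E_{K'}$. ∎

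## 5. One-parameter subgroups of $U$

Write elements of $U$ as $1+\sum_{i\geq1}\xi_iT^i$, where $T(x)=x^p$ and $Ta=a^pT$. The bound in the next lemma matches Palmieri's Hopf algebra $D$ [P1, P3].

**Lemma 5.1.** *Let $\phi:\alpha_{p^r}\to U_K$ be a closed embedding, with $1\le r\le\infty$. Then $r<\infty$, and $\xi_i\in K[s^{1/p^i}]/(s)$ for all $i$.*

*Proof.* The elements $\xi_1,\dots,\xi_i$ generate a sub-Hopf algebra, necessarily of the form $K[s^{1/p^{r_i}}]/(s)$. If $r_i>r_{i-1}$, then $\xi_i$ involves the monomial $s^{1/p^{r_i}}$. Put
$$n(l)=\min\{i:r_i\ge l\},$$
which is $\infty$ for $l>r$. Say that a monomial $s^q$ has level $l$ if the denominator of $q$ is $p^l$.

Since $\alpha_{p^r}$ is commutative, the series
$$\Theta=\sum_{i,j\ge1}\bigl(\xi_i\otimes\xi_j^{p^i}\bigr)T^{i+j}$$
is symmetric in the two tensor factors. Let $m,l$ be integers with $1\le m,l\le r$. The $(i,j)$ term can involve a monomial of levels at least $(m,l)$ only if $i\ge n(m)$ and $j\ge n(l+i)$. It does involve one when both are equalities. Comparing the lowest powers of $T$ at which such monomials occur gives
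$$n(m)+n\bigl(l+n(m)\bigr)=n(l)+n\bigl(m+n(l)\bigr),\tag{2}$$
where both sides may be infinite.

Put $t=n(1)$ and $\rho=r_t$. If $r>\rho$, take $(m,l)=(\rho,\rho+1)$ in (2). Then
$$t+n(\rho+1+t)\ge t+1+n(\rho+1+t),$$
so $n(\rho+1+t)=\infty$. In every case $r\le\rho+t<\infty$. Taking $(m,l)=(1,r)$ gives $n(1+n(r))=\infty$, so $n(r)\ge r$.

If $r>t$, put $j=n(t+1)$. The lowest nonzero coefficient of $\Theta$ is $\xi_t\otimes\xi_j^{p^t}$. Its symmetry gives $r_j=\rho+t\ge r$, so $n(t+1)=n(r)$.

We conclude that $n(l)\ge t\ge l$ for $l\le t$, and $n(l)=n(r)\ge l$ for $t<l\le r$. Hence $r_i\le i$. ∎

The quotients of $\alpha_{p^r}$ are the $\alpha_{p^{r'}}$ with $r'\le r$, and the quotient maps respect $u$. So the lemma also gives the description of the points of $V$ stated in §1.

**Lemma 5.2.** *Every geometric point of $V$ of depth one is obtained from some $\phi_t$ by conjugation and rescaling.*

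*Proof.* Put $y=s^{1/p}$. Since $Ty=0$, such a point has the form $1+yA$ with $A$ a series in $T$ over $K$. Write $A=T^tg$ with $g=g_0+g_1T+\cdots$ invertible. Conjugation by $g$ gives $1+g_0yT^t$. ∎

## 6. The nilpotence theorems

**Proposition 6.1.** *Betti realization and the functors $\mathcal C\to\mathcal K(H)$ attached to test pairs form a detecting family.*

*Proof.* Let $\Sigma$ be a nonzero system. Apply Lemma 3.2 successively to $\tau,v_0=p,v_1,v_2,\dots$. Then $\Sigma$ survives under Betti realization, or in some $\mathcal K_n[v_n^{-1}]$, or in every $\mathcal K_n$. In the last case it survives in $\mathcal K_\infty$.

The category $\mathcal K_n[v_n^{-1}]$ embeds in the perfect complexes on the height $n$ stratum. For $n=0$, the fibre functor is faithful.

For $0<n<\infty$, extend scalars to $\overline{\mathbb F}_p$ and restrict to the Sylow pro-$p$ subgroup of the stabilizer group. Both operations are faithful. Theorem D gives a subgroup $E$ on which $\Sigma$ survives. It is commutative and killed by $p$, because its coordinate ring is generated by primitives. As $E$ lies in a division algebra, it has order $1$ or $p$. In the second case $(p-1)\mid n$.

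For $n=\infty$, restriction to $U$ is faithful, because $\mathbb G_m$ is linearly reductive. Theorem D gives a subgroup $E\subset U_K$ killed by $p$. We have
$$(1+aT^t+\cdots)^p=1+a^{1+p^t+\dots+p^{(p-1)t}}T^{pt}+\cdots,$$
so $U$ has no $p$-torsion over reduced rings. Thus $E_{\rm red}$ is trivial, and $F$ is locally nilpotent on the primitives of $E$. Since $\dim\ker F\le1$, the primitives have a finite or infinite basis $y_1,y_2,\dots$ with $Fy_1=0$ and $Fy_{j+1}=y_j$. Hence $E\cong\alpha_{p^r}$, and $r<\infty$ by Lemma 5.1. ∎

Theorem A now follows from Lemma 3.1. The same lemma, together with (G), (F), Lemma 5.1 and [HS], shows that **the table in §1 lists all primes of $\mathcal C$**.

**Proof of Theorem C.** Burklund–Hahn–Senger [BHS] construct a class $\mathit{ta}$ with two properties. Inverting it gives $C_2$-equivariant Betti realization. Its cofibre is a commutative algebra whose compact Artin–Tate modules form the category
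$$\mathcal K_0\otimes_{\mathbb Z_2}\operatorname{Perf}(H\underline{\mathbb Z}_2).$$
Passing to the underlying $C_2$-representation defines $\mathcal F^h$. Taking geometric fixed points and base changing along $\Phi^{C_2}H\underline{\mathbb Z}_2\to\mathbb F_2$ defines $\mathcal F^\Phi$.

Apply Lemma 3.2 to $\mathit{ta}$ and then to $2$. After inverting $2$, the fibre functor at height $0$ is faithful. It remains to treat a nonzero system $\Sigma$ in $\mathcal K_1\otimes\operatorname{Perf}(H\underline{\mathbb F}_2)$.

Let $a_\sigma$ and $u_\sigma$ be the usual Euler and orientation classes. Inverting $u_\sigma$ embeds this category in $\operatorname{Perf}(\mathcal M_{\ge1}\times BC_2)$. If $\Sigma$ survives there, repeat the proof of Proposition 6.1 with an extra factor $C_2$.

- At finite height, the projection of $E$ to the stabilizer group has order at most $2$.
- At infinite height, $E_{\rm red}\subset C_2$, so $E=(E\cap U)\times E_{\rm red}$. The first factor is some $\alpha_{2^r}$, as before.

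In both cases $E\subset H\times C_2$ for a test pair.

Otherwise a power of $u_\sigma$ is null. Since $u_\sigma$ is invertible on $\operatorname{cone}a_\sigma$, that cone is null, and $\Sigma$ survives inverting $a_\sigma$. This replaces $H\underline{\mathbb F}_2$ by its geometric fixed points, whose homotopy ring is $\mathbb F_2[u_\sigma/a_\sigma]$. Apply Lemma 3.2 to the generator $u_\sigma/a_\sigma$. A power of it is null, so $\Sigma$ survives along $\mathcal F^\Phi$. The proof of Proposition 6.1 and Lemma 3.1 finish the argument. ∎

## 7. Constructing finite motivic spectra

### From algebra to motivic spectra

**Lemma 7.1.** *For $n<\infty$ and $E\in\mathcal K_n$, there is $X\in\mathcal C$ whose support consists exactly of the algebraic points of height at least $n$ at which $E$ is supported. For $E\in\mathcal K_\infty$, there is $X\in\mathcal C$ with $\operatorname{supp}X\cap V=\operatorname{supp}E$.*

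*Proof.* Each functor $i^*$ in $\mathcal C\to\mathcal K_0\to\mathcal K_1\to\cdots$ is base change to an algebra $A=\operatorname{cone}(v:L\to1)$. Its image thickly generates its target. Thus restriction of scalars $i_*$ preserves finite objects, and $i_*E$ is supported where $v$ vanishes. It suffices to prove $\langle i^*i_*E\rangle=\langle E\rangle$.

There is a natural triangle
$$i^*i_*E\to E\xrightarrow{\ \delta_E\ }L\otimes E[2].$$
Indeed, the fibre of $A\otimes A\to A$ is $L\otimes A[1]$. It is concentrated in one degree of the standard $t$-structure, or of the synthetic $t$-structure [Ps] when $v=\tau$. Its bimodule structure therefore factors through $\pi_0(A\otimes A)=A$.

The triangle gives $i^*i_*E\in\langle E\rangle$. The map $\delta$ vanishes on the image of $i^*$, where the counit splits. The objects on which $\delta$ is nilpotent form a thick subcategory, so $\delta_E$ is always nilpotent. Hence $E\in\langle\operatorname{cone}\delta_E\rangle$.

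For $E\in\mathcal K_\infty$, first lift $E$ to some $\mathcal K_n$. ∎

Let $\mathcal W_N=(x)/(x^{N+1})$ be the rank $N$ bundle on $\mathcal M$ of truncated functions on the formal group. It is filtered by powers of $\omega$. Pullback along it therefore sends $\mathcal K(GL_{N,\mathbb F_p})$ into $\mathcal K_1$.

### Infinite height

**Proposition 7.2.** *The supports of objects of $\mathcal K_\infty$ are exactly the invariant closed subsets of $V$ cut out by finitely many equations.*

*Proof.* An object of $\mathcal K_\infty$ involves only finitely many of the $\xi_i$. Its support is therefore closed and finitely defined, by (G). It is clearly invariant.

Conversely, let $Z\neq\emptyset$ be such a set, with equations involving only $\xi_1,\dots,\xi_r$. Put $N=p^r$. The action on $\mathcal W_N$ gives a map $\pi:V\to V_r(GL_N)$, and $Z=\pi^{-1}(Z')$ for $Z'=\overline{\pi(Z)}$. The set $Z'$ is a closed cone. It is stable under the smooth group $G$ that is the image of $U\rtimes\mathbb G_m$ in $GL_N$.

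Choose a degree in which homogeneous equations cut out $Z'$. Form the direct sum of all tensor products of the classes (FS) in the corresponding cohomological degree $2q$. Let $W$ be the subspace of its source whose associated functions vanish on $Z'$. This is a $G$-submodule, so we obtain
$$f_0:W\to1[2q]\qquad\text{in }\mathcal K(G).$$
Let $d=\dim W$. If $d=0$, then $Z=V$ and we take the unit. Assume $d>0$.

For $\phi\in V(K)$, the module $\phi^*W$ is trivial. So $\phi^*f_0$ is a tuple of cohomology classes $(\zeta_1,\dots,\zeta_d)$. By construction, $\phi\in Z$ if and only if no $\operatorname{cone}\zeta_i$ lies in $\mathfrak u$.

Put
$$f=f_0^{\otimes(d+1)},\qquad D=d^{d+1},\qquad Y=\operatorname{fib}f,\qquad X=S_{D,1}(Y).$$

If $\phi\notin Z$, one component of $\phi^*f$ is invertible modulo $\mathfrak u$. In that Verdier quotient $\phi^*Y\cong1^{\oplus(D-1)}$, so $\phi^*X=0$ by (St).

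If $\phi\in Z$, then $B=\bigotimes\operatorname{cone}\zeta_i$ is not in $\mathfrak u$. Every component of $\phi^*f$ is divisible by some $\zeta_i^2$, so $\phi^*f\otimes B=0$. Thus $\phi^*Y\to1^{\oplus D}$ becomes split surjective after tensoring with $B$. Take the $\ell$-th tensor power and apply the idempotent. This shows that $\phi^*X\otimes B^{\otimes \ell}$ has
$$S_{D,1}(1^{\oplus D})\otimes B^{\otimes \ell}$$
as a summand. The first factor is a nonzero sum of copies of $1$. Hence $\phi^*X\notin\mathfrak u$. ∎

For $p=2$, the category $\mathcal K_\infty$ is the bounded derived category of finite graded modules over the Steenrod algebra. Proposition 7.2 and the proof of Proposition 6.1 thus give a classification of the kind conjectured in [P2].

### Separating $\mathbb Z/p$ from depth at least two

**Lemma 7.3.** *Let $r\ge2$. There is $X\in\mathcal K(GL_{N,\mathbb F_p})$ that is not $u$-perfect along any homomorphism $\mathbb Z/p\to GL_N(K)$, and is $u$-perfect along every embedding $\alpha=\alpha_{p^r}\hookrightarrow GL_{N,K}$.*

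*Proof.* We may assume $N\ge2$. Let $W=S_{N,r}(\mathbb F_p^N)$ and $d=(\dim W)/p$. Let $\mathcal E$ be the tautological subbundle on the Grassmannian $\mathrm{Gr}_d(W)$. Put
$$\mathcal S=\mathcal End\bigl(S_{d,r}\mathcal E\bigr),\qquad X=R\Gamma(\mathrm{Gr}_d(W),\mathcal S).$$

An element $\gamma$ with $\gamma^p=1$ fixes some $d$-dimensional subspace $y\subset W_K$ pointwise. The unit and evaluation maps $1\to X\to\mathcal S_y$ are $\gamma$-equivariant. Their composite is a nonzero map to a trivial module. So $1$ is a summand of $X$ over $\mathbb Z/p$.

Now consider $\alpha$. The module $W_K$ is free over its group algebra, so
$$\dim W_K^\alpha=(\dim W)/p^r<d.$$
At every $\alpha$-fixed point $y$ of the Grassmannian, $\alpha$ therefore acts nontrivially on $\mathcal E_y$. By (St), $\mathcal S_y$ is $u$-free.

Every affine open $\operatorname{Spec}B$ of the Grassmannian is $\alpha$-stable. We claim that $Q=\Gamma(\operatorname{Spec}B,\mathcal S)$ is $u$-free. It is a finite module over the invariant subring $B_0=B^{p^r}$. Let $\mathfrak m\subset B_0$ be maximal, and let $y$ be the unique point above it, with stabilizer $\alpha_y$.

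Filter $Q/\mathfrak m^jQ$ by powers of the ideal of the orbit $\alpha/\alpha_y$. The quotients are induced from $\alpha_y$-modules of the form $\mathcal S_y\otimes M$.

- If $\alpha_y=\alpha$, they are filtered by copies of $\mathcal S_y$.
- If $\alpha_y\ne\alpha$, they are filtered by copies of the regular representation of the nontrivial quotient $\alpha/\alpha_y$.

In both cases they are $u$-free.

Free $K[u]/u^p$-modules are both projective and injective. The completion $\lim_jQ/\mathfrak m^jQ$ is thus a product of free modules, and so is free. The finite $B_0$-module $\ker u/\operatorname{im}u^{p-1}$ attached to $Q$ therefore vanishes after completion at every $\mathfrak m$. This proves the claim.

The Čech complex now represents $X$ by a bounded complex of $u$-free modules. Its cohomology is finite-dimensional, so $X$ is $u$-perfect. ∎

**Proposition 7.4.** *In each of the following cases, some object of $\mathcal C$ is supported at $z$ and not at $z'$.*

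1. *$z$ is algebraic and $z'=k_n$; or $z'$ has smaller height than $z$.*
2. *$z=k_n$ or $a_n$, with $0\le n\le\infty$, and $z'$ is some $e_m$ or a nontrivial point of $V$.*
3. *$z=e_m$ and $z'=\phi_t$ with $t<m$.*
4. *$z=e_m$ and $z'\in V$ has depth at least two.*

*Proof.* (1) By Lemma 7.1, applied to the unit of $\mathcal K_n$, the set $A_n$ of algebraic points of height at least $n$ is a support. For $z=k_n$, use $\nu M$ for a generalized Moore spectrum $M$ of suitable type.

(2) Choose $N$ so that the action defining $z'$ is nontrivial on $\mathcal W_N$. Let $r$ be its depth, or $1$ if $z'=e_m$. Let $Y$ be the dual of the reduced suspension spectrum of $\mathbb P^N$, so that $\mathcal F_Y=\mathcal W_N$. Put $X=S_{N,r}(Y)$.

The Betti realization of $X$ has nonzero free homology concentrated in even degrees, and $\mathcal F_X$ is a nonzero vector bundle. So $X$ is supported at every $k_n$ and $a_n$. By (St) it is not supported at $z'$.

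(3) Take $N=p^t$. The automorphism $\gamma$ acts trivially on $\mathcal W_N$, and $\phi_t$ does not. Apply Lemma 7.1 to $S_{N,1}(\mathcal W_N)$.

(4) Let $r$ be the depth of $z'$, and choose $N$ so that $\alpha_{p^r}$ acts faithfully on $\mathcal W_N$. Pull back the object of Lemma 7.3 to $\mathcal K_1$, and apply Lemma 7.1. ∎

## 8. Proof of Theorem B

### The primes

The list is complete by §6. Proposition 7.4 distinguishes any two points that are not both in $V$.

Every invariant closed subset of $V$ is an intersection of finitely defined ones: take the preimages of the closures of its projections to the coefficients of $\xi_1,\dots,\xi_r$. Proposition 7.2 and Lemma 7.1 therefore give the stated criterion for two points of $V$. This proves (1).

### Necessity of the conditions

Let $Z=\operatorname{supp}X$ be nonempty. Condition (a) is Proposition 7.2. The assertions involving only the $k_n$ are classical [Ra, HS]. The arrow $a_n\to a_{n+1}$ holds because the ordinary support of a perfect complex is closed. The arrow $e_m\to a_{(p-1)m}$ holds because a complex that is not perfect is nonzero.

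*The arrow $k_n\to a_n$, for $0\le n\le\infty$.* Let $E$ be motivic Morava $K$-theory, formed from $BPGL$, so that $E_{**}=K(n)_*[\tau]$. If $a_n\notin Z$, then $E_{**}(X/\tau)=0$, and $\tau$ acts invertibly on $E_{**}X$. By induction on cells, $E_{a,b}X$ vanishes when $a-2b$ is sufficiently negative. Since $\tau$ raises $a-2b$ by $2$, we get $E_{**}X=0$. Inverting $\tau$ gives $k_n\notin Z$.

*Condition (b).* It follows that $\mathcal F_X\ne0$, so its ordinary support contains the closed point $a_\infty$. The complex $\mathcal F_X$ is defined over the sub-Hopf algebroid of $BP_*BP$ generated by the $v_i$ and $t_i$ with $i\le N$, for some $N$. For $n>N$, all these generators vanish on the data defining $a_n$ and $e_n$. The fibres there agree with the fibre at $a_\infty$, with trivial action. So $a_n,e_n\in Z$.

For the last two arrows we use semicontinuity. Let $R=K[[z]]$, and let $P$ be a complex over $R[u]/u^p$ that is perfect over $R$. If its special fibre is $u$-perfect, then $P$ has bounded Tor against the residue field of the local ring $R[u]/u^p$. So $P$ is perfect, and its generic fibre is $u$-perfect.

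*The arrow $e_m\to e_{m+1}$.* Apply semicontinuity to the deformation in (F).

*The arrow $e_m\to\phi_m$.* Let $(\Gamma,\gamma)$ define $e_m$, and rescale the coordinate:
$$\Gamma_z(x,x')=z^{-1}\Gamma(zx,zx'),\qquad\gamma_z(x)=z^{-1}\gamma(zx).$$
The generic fibre is isomorphic to $(\Gamma,\gamma)$, and the special fibre of $\Gamma_z$ is additive. Put $w=z^{p^m-1}$. The operator $\Delta=(\gamma_z^*-1)/w$ preserves $R[[x]]$, and it reduces to $cx^{p^m}\partial_x$ modulo $z$.

Let $H\subset\mathbb G_{a,R}$ be the finite flat subgroup $y^p=w^{p-1}y$. The series
$$\sum_{d=0}^{p-1}\frac{y(y-w)\cdots(y-(d-1)w)}{d!}\,\Delta^dx$$
takes the value $\gamma_z^j(x)$ at $y=jw$. It defines a homomorphism $H\to\operatorname{Aut}(\Gamma_z)$ generically, and hence over $R$ by flatness. Its special fibre is $x+cyx^{p^m}$, a rescaling of $\phi_m$.

The group algebra of $H$ is $R[u]/u^p$, where $u(g)=(g(w)-g(0))/w$. This element is $(\gamma_z-1)/w$ generically and is the usual $u$ on the special fibre. Semicontinuity gives the arrow.

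### Sufficiency of the conditions

Let $Z$ satisfy (a)–(c). By part (1), it defines a subset of the spectrum. We show that this subset is constructible and closed under specialization.

Each tail $\{k_j:n\le j\le\infty\}$ with $n<\infty$ is constructible. It equals $\operatorname{supp}\nu M\setminus A_0$, for $M$ of type $n$. Each set $A_n\setminus A_{n+1}$ is constructible and has at most two points, which Proposition 7.4(2) separates. So every point of finite height is a constructible set.

By Proposition 7.2 and Lemma 7.1, there is an $X$ with $\operatorname{supp}X\cap V=Z\cap V$. Both $Z$ and $\operatorname{supp}X$ satisfy (b) and (c). They therefore differ by finitely many points of finite height and possibly a tail of the $k_j$. Hence $Z$ is constructible.

Proposition 7.4 and Lemma 5.2 bound the specializations of each point:

- $k_n$ specializes only to points $k_j$ and $a_j$ with $n\le j\le\infty$.
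- $a_n$ specializes only to points $a_j$ with $n\le j\le\infty$.
- $e_m$ specializes only to points $e_j$ and $\phi_j$ with $j\ge m$, and to points $a_j$ with $(p-1)m\le j\le\infty$.
- A point of $Z\cap V$ specializes only to points of $\operatorname{supp}X\cap V=Z\cap V$.

By (b) and (c), $Z$ is closed under specialization. So $Z$ is a support, by (T). The final assertions of Theorem B also follow from (T). ∎

**Corollary 8.1.** *The category $\mathcal C$ has exactly continuum many primes.*

*Proof.* The upper bound holds because $V$ is the spectrum of a countable ring.

The points of depth at most two with $\xi_1=0$ form an invariant closed set. They are the series
$$1+s^{1/p^2}A+s^{1/p}B,$$
where $A$ and $B$ are arbitrary series in $T$ of order at least two. On the invariant open subset where $A$ has order exactly two, write $B=QA$ with $Q=\sum q_jT^j$. The $q_j$ are regular functions there.

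Conjugation by $g$ sends $Q$ to $(g_0Q+g_1T)g_0^{-1}$, and rescaling sends it to $c^pQc^{-1}$. So the condition $q_j=0$ is invariant for each $j\ge2$. By Theorem B(1), the actions
$$x+s^{1/p^2}x^{p^2}+s^{1/p}\sum_{j\in J}x^{p^{j+2}},\qquad J\subset\{2,3,\dots\},$$
define pairwise distinct primes. ∎

## References

[An] M. Andrews, *New families in the homotopy of the motivic sphere spectrum*, Proc. AMS 146 (2018).

[B1] P. Balmer, *The spectrum of prime ideals in tensor triangulated categories*, J. reine angew. Math. 588 (2005).

[B2] P. Balmer, *Spectra, spectra, spectra*, Algebr. Geom. Topol. 10 (2010).

[BCR] D. Benson, J. Carlson, J. Rickard, *Thick subcategories of the stable module category*, Fund. Math. 153 (1997).

[BH] T. Barthel, D. Heard, *Algebraic chromatic homotopy theory for $BP_*BP$-comodules*, arXiv:1708.09261.

[BHS] R. Burklund, J. Hahn, A. Senger, *Galois reconstruction of Artin–Tate $\mathbb R$-motivic spectra*, arXiv:2010.10325.

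[BIKP] D. Benson, S. Iyengar, H. Krause, J. Pevtsova, *Stratification for module categories of finite group schemes*, J. AMS 31 (2018).

[BS] P. Balmer, B. Sanders, *The spectrum of the equivariant stable homotopy category of a finite group*, Invent. Math. 208 (2017).

[DHS] E. Devinatz, M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory I*, Ann. Math. 128 (1988).

[Dr] V. Drinfeld, *Elliptic modules*, Mat. Sb. 94 (1974).

[FP] E. Friedlander, J. Pevtsova, *Π-supports for modules for finite group schemes*, Duke Math. J. 139 (2007).

[FS] E. Friedlander, A. Suslin, *Cohomology of finite group schemes over a field*, Invent. Math. 127 (1997).

[Gh] B. Gheorghe, *Exotic motivic periodicities*, arXiv:1709.00915.

[Go] P. Goerss, *Quasi-coherent sheaves on the moduli stack of formal groups*, arXiv:0802.0996.

[GWX] B. Gheorghe, G. Wang, Z. Xu, *The special fiber of the motivic deformation of the stable homotopy category is algebraic*, Acta Math. 226 (2021).

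[HO1] J. Heller, K. Ormsby, *Galois equivariance and stable motivic homotopy theory*, arXiv:1401.4728.

[HO2] J. Heller, K. Ormsby, *The stable Galois correspondence for real closed fields*, arXiv:1701.09099.

[HO3] J. Heller, K. Ormsby, *Primes and fields in stable motivic homotopy theory*, arXiv:1608.02876.

[Ho] J. Hornbostel, *Some comments on motivic nilpotence*, arXiv:1511.07292.

[HS] M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory II*, Ann. Math. 148 (1998).

[Ja] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., AMS, 2003.

[Jo] R. Joachimi, *Thick ideals in equivariant and motivic stable homotopy categories*, arXiv:1503.08456.

[Kr] A. Krause, *Periodicity in motivic homotopy theory and over $BP_*BP$*, thesis, Bonn, 2018.

[Le] M. Levine, *A comparison of motivic and classical stable homotopy theories*, J. Topol. 7 (2014).

[Ma] J. P. May, *A general algebraic approach to Steenrod operations*, Lecture Notes in Math. 168 (1970).

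[Mo] J. Morris, *Periodic phenomena in stable motivic homotopy theory*, arXiv:2607.18165.

[P1] J. Palmieri, *Quillen stratification for the Steenrod algebra*, Ann. Math. 149 (1999).

[P2] J. Palmieri, *Stable homotopy over the Steenrod algebra*, Mem. AMS 151 (2001).

[P3] J. Palmieri, *Toward Quillen stratification for the odd primary Steenrod algebra*, arXiv:2611.04013.

[Ps] P. Pstrągowski, *Synthetic spectra and the cellular motivic category*, Invent. Math. 232 (2023).

[Ra] D. Ravenel, *Nilpotence and Periodicity in Stable Homotopy Theory*, Princeton, 1992.

[SFB1] A. Suslin, E. Friedlander, C. Bendel, *Infinitesimal 1-parameter subgroups and cohomology*, J. AMS 10 (1997).

[SFB2] A. Suslin, E. Friedlander, C. Bendel, *Support varieties for infinitesimal group schemes*, J. AMS 10 (1997).

[SS] J. P. Schemeil, F. Sparks, *Tate and Artin–Tate motivic tensor-triangular geometry*, arXiv:2610.40806.
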